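\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
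\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}

\begin{document}

\title[A counterexample to Stanley's $M$-sequence conjecture]{Intersection cohomology of toric varieties and a counterexample to Stanley's $M$-sequence conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{05E45, 14F43, 14M25, 52B05, 52B20}

\begin{abstract}
Stanley conjectured in 1987 that the toric $g$-vector of every convex polytope is an $M$-sequence, as it is for simplicial polytopes. We disprove this conjecture. For every $k\geq 7$, we construct rational polytopes whose toric $g$-vector and toric $h$-vector both violate Macaulay's inequality between degrees $k$ and $k+1$, and do so by a power.

It follows that the intersection cohomology of a projective toric variety, and the stalk of the intersection complex of an affine toric variety, need not admit any graded commutative ring structure generated in degree two.
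\end{abstract}

\maketitle

\section{Introduction}

In this article, we show that the intersection Betti numbers of a toric variety can grow faster than the Hilbert function of any standard graded algebra. The examples come from cones whose intersection cohomology in low degrees can be computed by counting cells in an overlay of polyhedral subdivisions.

\medskip
\noindent\textbf{Intersection cohomology of toric varieties.}
Let $P$ be a convex polytope of dimension $d$. Stanley \cite{Sta87} attached to the face lattice of $P$ two sequences of integers, the \emph{toric $h$-vector} $(h_0,\ldots,h_d)$ and the \emph{toric $g$-vector} $(g_0,\ldots,g_{\lfloor d/2\rfloor})$. They determine each other, since $h_j=h_{d-j}=g_0+\cdots+g_j$ for $j\leq d/2$. Suppose that $P$ is rational. Let $X_P$ be the projective toric variety of the fan over the faces of $P$, and let $X$ be the affine toric variety of the cone $\sigma$ over $P$, which has dimension $n=d+1$. Then by \cite{DL91,Fie91},
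\begin{equation}\label{eqn:IH}
h_j(P)=\dim \IH^{2j}(X_P),\qquad g_j(P)=\dim \cH^{2j-n}(\IC_X)_{x_\sigma},
\end{equation}
where $x_\sigma$ is the torus fixed point. The groups in the remaining degrees vanish.

These numbers also govern the Hodge theory of toric singularities. Kim and Venkatesh showed that $g_j(P)$ is the dimension of the torus-invariant part of $\cH^{2j-n}(\gr_{-j}\DR\IC_X^H)$, see \cite{KV24} and \cite[\S 3.3]{KV25}. They also proved that the local cohomology modules of $X$ are built from the intersection cohomology Hodge modules of its invariant subvarieties \cite[Theorem 1.1]{KV25}. When $P$ is simplicial, the multiplicities at $x_\sigma$ are the numbers $g_j(P)$, and restrictions on the $g$-vector become restrictions on the depth of the Du Bois complexes \cite[Theorem 1.5, Proposition 1.6]{KV25}. One would therefore like to know which sequences occur as toric $g$-vectors.

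\medskip
\noindent\textbf{$M$-sequences and the $g$-theorem.}
A sequence $(a_0,a_1,\ldots)$ is an \emph{$M$-sequence} if it is the Hilbert function of a commutative graded algebra over a field which is generated in degree one. By Macaulay's theorem, this amounts to $a_0=1$ together with an explicit upper bound for each $a_{k+1}$ in terms of $a_k$. These bounds imply
\begin{equation}\label{eqn:Macaulay}
a_{k+1}\leq a_k^{\,1+1/k}\qquad\text{for all }k\geq 1.
\end{equation}
The $g$-theorem of Billera--Lee \cite{BL81} and Stanley \cite{Sta80} says that the $g$-vectors of simplicial polytopes are exactly the finite $M$-sequences. Stanley's half of the proof uses two properties of the cohomology of a simplicial projective toric variety: it satisfies hard Lefschetz, and it is a ring generated in degree two.

\medskip
\noindent\textbf{Stanley's conjecture.}
For a general polytope, intersection cohomology retains the first property, but it has no natural product. Stanley conjectured in \cite{Sta87} that the toric $g$-vector of every convex polytope is nonetheless an $M$-sequence. We refer to \cite[\S 4]{Sta04} and \cite[\S 1.2]{Bra06} for accounts of this problem, and to \cite[\S 1]{GG26} for a recent discussion in connection with Kazhdan--Lusztig polynomials.

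Several consequences of the conjecture are known to hold. The numbers $g_j$ are non-negative, by Stanley for rational polytopes and by Karu \cite{Kar04} in general. Bayer \cite{Bay98} proved that $g_j\leq\binom{g_1+j-1}{j}$, which for $j=2$ is the first of Macaulay's inequalities. Kalai proved that $g_k=0$ implies $g_{k+1}=0$, see \cite[Theorem 1.4]{Bra06}. The proofs of the last two results use the monotonicity theorem of Braden--MacPherson \cite{BM99}.

\subsection{The counterexamples}
Our main result is that the conjecture is false, already for rational polytopes, and that it fails in every degree from $7$ on.

\begin{theo}\label{theo:main}
Let $k\geq 7$. There are rational convex polytopes $P_L$, indexed by large integers $L$, such that
$$ g_k(P_L)\leq h_k(P_L)=O\big(L^{2k^2-k-1}\big)\qquad\text{and}\qquad h_{k+1}(P_L)\geq g_{k+1}(P_L)=(1+o(1))\,L^{2k^2+k-2}$$
as $L\to\infty$. In particular, for $L\gg0$ we have
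$$ g_{k+1}(P_L)>h_k(P_L)^{1+1/k},$$
and neither the toric $g$-vector nor the toric $h$-vector of $P_L$ is an $M$-sequence.
\end{theo}

Since the obstruction is numerical, it excludes every commutative product generated in degree two, whether or not the product is related to the geometry.

\begin{coro}\label{coro:no-ring}
There is a projective toric variety whose intersection cohomology admits no structure of a graded commutative algebra generated in degree two. There is an affine toric variety $X$ for which the same holds for the stalk $\bigoplus_i\cH^{i-\dim X}(\IC_X)_{x_\sigma}$, graded by $i$.
\end{coro}

\subsection{The size of the failure}
The exponent obtained in Theorem \ref{theo:main} is only slightly larger than $1+1/k$. For large $k$, a variant of the construction nearly doubles the term $1/k$.

\begin{theo}\label{theo:exponent}
Let $\varepsilon>0$. For every sufficiently large $k$, there are rational convex polytopes $P$, with $g_{k+1}(P)$ arbitrarily large, such that
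$$ g_{k+1}(P)\geq h_k(P)^{1+(2-\varepsilon)/k}\geq g_k(P)^{1+(2-\varepsilon)/k}.$$
\end{theo}

\begin{rema}
Our polytopes have very large dimension, which grows with $L$. We do not know the smallest dimension of a counterexample, whether Macaulay's inequality holds for $2\leq k\leq 6$, or whether the constant $2$ in Theorem \ref{theo:exponent} is optimal.
\end{rema}

Let us describe the mechanism. The number $g_{k+1}$ of a cone is a sum of contributions from its faces. Besides simplicial faces with $k+1$ rays, there are contributions from faces of dimension $2k+1$ with $g_k\neq0$. Our cones have very many faces of the latter kind, and the point is to show that these do not force $g_k$ to be large. We split the contributions to $g_k$ into two groups. The Decomposition theorem shows that there are few contributions in the first group. Those in the second group cancel to leading order, because of a deletion--contraction formula for Lawrence extensions.

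\medskip
\noindent\textbf{Outline of the paper.}
In \S\ref{sec:prelim}, we collect the facts about $g$-polynomials and $M$-sequences that we need. In \S\ref{sec:Cayley}, we study the top coefficient of the $g$-polynomial of a Cayley cone. In \S\ref{sec:set-systems}, we attach a cone to a system of finite sets and compute its $g$-polynomial in low degrees. In \S\ref{sec:counterexample}, we choose the set system and prove Theorems \ref{theo:main} and \ref{theo:exponent} and Corollary \ref{coro:no-ring}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The $g$-polynomial of a cone}
All real vector spaces carry a rational structure, and all cones are rational, polyhedral and strongly convex. For a cone $\sigma$, we write $\langle\sigma\rangle$ for its linear span and $d_\sigma$ for its dimension. The notation $\tau\preceq\sigma$ means that $\tau$ is a face of $\sigma$, possibly $0$ or $\sigma$. We put $[n]=\{1,\ldots,n\}$.

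Following \cite{Sta87}, the polynomial $g_\sigma(t)$ is equal to $1$ if $\sigma=0$. Otherwise, it is the unique polynomial of degree less than $d_\sigma/2$ such that
$$ t^{d_\sigma}g_\sigma(t^{-1})=\sum_{\tau\preceq\sigma}g_\tau(t)(t-1)^{d_\sigma-d_\tau}.$$
If $\sigma$ is the cone over a polytope $P$, then $g_\sigma(t)=\sum_jg_j(P)t^j$, and we also write $g_j(\sigma)$ and $h_j(\sigma)$ for $g_j(P)$ and $h_j(P)$. It will be convenient to use the rational functions
$$ G_\sigma=\frac{g_\sigma(t)}{(1-t)^{d_\sigma}},\qquad G^\circ_\sigma=\frac{t^{d_\sigma}g_\sigma(t^{-1})}{(1-t)^{d_\sigma}}.$$
After replacing $t$ by $t^{-1}$, the recursion reads
\begin{equation}\label{eqn:recursion}
G_\sigma=\sum_{\tau\preceq\sigma}G_\tau^\circ.
\end{equation}
Note that $G^\circ_\tau$ vanishes at $t=0$ to order $d_\tau-\deg g_\tau\geq d_\tau/2$.

We call $\sigma$ a \emph{pyramid} over $\tau$ if $\sigma=\tau+\RR_{\geq0}v$ with $v\notin\langle\tau\rangle$. In this case $g_\sigma=g_\tau$, so that
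\begin{equation}\label{eqn:pyramid}
G_\sigma=\frac{1}{1-t}\,G_\tau,\qquad G^\circ_\sigma=\frac{t}{1-t}\,G^\circ_\tau.
\end{equation}

\subsection{A consequence of the Decomposition theorem}
The next lemma is a special case of the monotonicity of intersection cohomology under subdivision \cite[Theorem 7.9]{Sta92}. We recall the argument. For the facts about toric morphisms, see \cite[Chapters 3 and 11]{CLS11}.

\begin{lemm}\label{lemm:spanning}
Let $\sigma$ be a cone generated by a finite set $V$ of non-zero rational vectors, and let $v\in V$. Then there is a subset $V'\subset V$ which contains $v$, is not contained in any proper face of $\sigma$, and satisfies $|V'|\leq d_\sigma-\deg g_\sigma$.
\end{lemm}

\begin{proof}
We may assume that $\sigma$ is full-dimensional. The star subdivision of $\sigma$ at $v$ consists of the cones $\tau$ and $\tau+\RR_{\geq0}v$, where $\tau$ runs over the faces not containing $v$. Refine it to a simplicial fan $\Sigma$ without adding rays. Every cone of $\Sigma$ is generated by linearly independent elements of $V$. If such a cone is not contained in a proper face of $\sigma$, then $v$ spans one of its rays. Let $e$ be the smallest dimension of a cone of $\Sigma$ not contained in a proper face of $\sigma$. It suffices to show that $\deg g_\sigma\leq d_\sigma-e$.

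Consider the proper birational morphism $f\colon X_\Sigma\to X_\sigma$. The fiber $f^{-1}(x_\sigma)$ is the union of the orbits of the cones not contained in a proper face of $\sigma$, so it has dimension $d_\sigma-e$. Since $X_\Sigma$ has quotient singularities, $\IC_{X_\sigma}$ is a direct summand of $Rf_*\QQ_{X_\Sigma}[d_\sigma]$ by the Decomposition theorem \cite{BBD82}. Proper base change and \eqref{eqn:IH} give $g_j(\sigma)\leq\dim H^{2j}(f^{-1}(x_\sigma),\QQ)$, and this is zero for $j>d_\sigma-e$.
\end{proof}

\subsection{$M$-sequences}
We only use the weak form \eqref{eqn:Macaulay} of Macaulay's inequalities, which has a short standard proof.

\begin{lemm}\label{lemm:LW}
If $(a_0,a_1,\ldots)$ is an $M$-sequence, then $a_{k+1}^k\leq a_k^{k+1}$ for all $k\geq1$.
\end{lemm}

\begin{proof}
By passing to an initial ideal, we find a set of monomials, closed under taking divisors, with exactly $a_j$ elements of degree $j$. View a monomial of degree $j$ as a weakly increasing $j$-tuple of indices. The monomials of degree $k+1$ then form a subset of $\mathbb{Z}^{k+1}$ whose image under each of the $k+1$ coordinate projections to $\mathbb{Z}^k$ has at most $a_k$ elements. The Loomis--Whitney inequality \cite{LW49} gives the assertion.
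\end{proof}

\section{Cayley cones}\label{sec:Cayley}

\subsection{The top coefficient}
Let $\bV=(V_\alpha)_{\alpha\in J}$ be a finite family of non-empty finite sets of rational points in a vector space $W$. Its \emph{Cayley cone} $C(\bV)\subset W\oplus\RR^J$ is generated by the vectors $(v,e_\alpha)$ with $\alpha\in J$ and $v\in V_\alpha$, where the $e_\alpha$ are the standard basis vectors. Its dimension is $|J|+c(\bV)$, where $c(\bV)$ is the dimension of the span of all differences $v-v'$ with $v,v'$ in the same set $V_\alpha$.

\begin{defi}
We denote by $\mu(\bV)$ the coefficient of $t^{c(\bV)}$ in $g_{C(\bV)}(t)$, and we put $\nu(\bV)=(-1)^{c(\bV)}\mu(\bV)$.
\end{defi}

\begin{lemm}\label{lemm:Cayley}
We have $\deg g_{C(\bV)}\leq c(\bV)$, and consequently
\begin{equation}\label{eqn:mu-nu}
G^\circ_{C(\bV)}\equiv\mu(\bV)\,t^{|J|}\pmod{t^{|J|+1}},\qquad \nu(\bV)=\lim_{t\to\infty}(1-t)^{|J|}G_{C(\bV)}.
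\end{equation}
Suppose that $\mu(\bV)\neq0$, and fix $\gamma\in J$ and $v_\gamma\in V_\gamma$. Then we can choose $v_\alpha\in V_\alpha$ for $\alpha\neq\gamma$ so that no proper face of $C(\bV)$ contains all the vectors $(v_\alpha,e_\alpha)$, $\alpha\in J$.
\end{lemm}

\begin{proof}
The case $J=\emptyset$ is trivial. Otherwise, apply Lemma \ref{lemm:spanning} to a generator $(v_\gamma,e_\gamma)$. Each coordinate of $\RR^J$ cuts out a proper face of $C(\bV)$, so the resulting set $V'$ contains a generator $(v_\alpha,e_\alpha)$ for every $\alpha\in J$. Hence
$$|J|\leq|V'|\leq|J|+c(\bV)-\deg g_{C(\bV)}.$$
This proves the degree bound, and \eqref{eqn:mu-nu} follows from the definitions. If $\mu(\bV)\neq0$, then $|V'|=|J|$, so $V'$ has exactly one element for each $\alpha$.
\end{proof}

\subsection{Lawrence extensions}
Let $\sigma\subset W$ be a cone, and let $z\in W$ be a non-zero rational vector with $\RR z\cap\sigma=0$. Then the image of $\sigma$ in $W/\RR z$ is strongly convex, and we denote it by $\sigma/z$. The \emph{Lawrence extension} of $\sigma$ along $z$ is the cone
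$$\Lambda(\sigma,z)=\sigma+\RR_{\geq0}\,e+\RR_{\geq0}(e+z)\subset W\oplus\RR e.$$
For Lawrence polytopes, the formula below is the familiar deletion--contraction recursion for the $h$-polynomial of a matroid, see \cite{BS90,HS02}. We need it for an arbitrary cone.

\begin{lemm}\label{lemm:Lawrence}
With the notation above, we have
$$G_{\Lambda(\sigma,z)}=\frac{1}{1-t}\,G_\sigma+\frac{t}{(1-t)^2}\,G_{\sigma/z}.$$
\end{lemm}

\begin{proof}
Write $\Lambda=\Lambda(\sigma,z)$. If $z\notin\langle\sigma\rangle$, then $\sigma/z\simeq\sigma$ and $\Lambda$ is a double pyramid over $\sigma$, so the formula follows from \eqref{eqn:pyramid}. Assume that $z\in\langle\sigma\rangle$. Then $d_\sigma\geq2$ and $d_\Lambda=d_\sigma+1$, and the assertion is that $g_\Lambda$ equals
$$\widetilde g=g_\sigma+t\,g_{\sigma/z}.$$
We argue by induction on $d_\sigma$. Let $\widetilde G$ and $\widetilde G^\circ$ be defined like $G_\Lambda$ and $G^\circ_\Lambda$, with $\widetilde g$ in place of $g_\Lambda$. Thus
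\begin{equation}\label{eqn:Gtilde}
\widetilde G=\frac{1}{1-t}\,G_\sigma+\frac{t}{(1-t)^2}\,G_{\sigma/z},\qquad \widetilde G^\circ=\frac{t}{1-t}\,G^\circ_\sigma+\frac{t}{(1-t)^2}\,G^\circ_{\sigma/z}.
\end{equation}

For $\tau\preceq\sigma$, let $\tau^*$ be the set of linear forms $\xi$ on $W$ which are non-negative on $\sigma$ and cut out $\tau$. This is a convex open subset of $\tau^\perp$. The faces of $\Lambda$ meeting $\sigma$ in $\tau$ are the following: $\tau$ itself; the cone $\tau+\RR_{\geq0}e$, if $\xi(z)>0$ for some $\xi\in\tau^*$; the cone $\tau+\RR_{\geq0}(e+z)$, if $\xi(z)<0$ for some $\xi\in\tau^*$; and $\Lambda(\tau,z)$, if $\xi(z)=0$ for some $\xi\in\tau^*$. Let $F_\tau$ be the sum of $G^\circ$ over these faces. There are three cases.
\begin{enumerate}
\item The function $\xi\mapsto\xi(z)$ has no zero on $\tau^*$. Then the faces are $\tau$ and one pyramid over it, so $F_\tau=G^\circ_\tau/(1-t)$.
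\item It takes both signs on $\tau^*$. Then $z\notin\langle\tau\rangle$ and $\tau/z\simeq\tau$. The faces are $\tau$, two pyramids and a double pyramid, so $F_\tau=G^\circ_\tau/(1-t)^2$. We write this as
\begin{equation}\label{eqn:Ftau}
F_\tau=\frac{1}{1-t}\,G^\circ_\tau+\frac{t}{(1-t)^2}\,G^\circ_{\tau/z}.
\end{equation}
\item It vanishes on $\tau^*$, that is, $z\in\langle\tau\rangle$. Then $F_\tau=G^\circ_\tau+G^\circ_{\Lambda(\tau,z)}$. If $\tau\neq\sigma$, the induction hypothesis and \eqref{eqn:Gtilde} for $\tau$ give \eqref{eqn:Ftau} again. If $\tau=\sigma$, then \eqref{eqn:Ftau} holds after replacing $G^\circ_\Lambda$ by $\widetilde G^\circ$.
\end{enumerate}
The map $\tau\mapsto\tau/z$ is a bijection from the faces in cases (2) and (3) to the faces of $\sigma/z$. Summing over $\tau$ and applying \eqref{eqn:recursion} to $\Lambda$, $\sigma$ and $\sigma/z$, we obtain $G_\Lambda-G^\circ_\Lambda+\widetilde G^\circ=\widetilde G$. In other words, $f=g_\Lambda-\widetilde g$ satisfies $f(t)=t^{d_\Lambda}f(t^{-1})$. Both $g_\Lambda$ and $\widetilde g$ have degree less than $d_\Lambda/2$, so $f=0$.
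\end{proof}

\subsection{An alternating sum}
We now single out one member of the family. For a finite set $J$ not containing $0$, put $J_0=J\cup\{0\}$. Given $\bV=(V_\alpha)_{\alpha\in J_0}$, we define
$$\overline\nu(\bV)=\sum_{J'\subset J}(-1)^{|J\setminus J'|}\,\nu\big((V_\alpha)_{\alpha\in J'_0}\big).$$

\begin{prop}\label{prop:nubar}
Let $\bV=(V_\alpha)_{\alpha\in J_0}$ be as above.
\begin{enumerate}
\item If $V_\gamma$ is a single point for some $\gamma\in J$, then $\overline\nu(\bV)=0$.
\item Suppose that $V_\alpha=\{v_\alpha,v_\alpha+z_\alpha\}$ for all $\alpha\in J$. If the family $(z_\alpha)_{\alpha\in J}$ is linearly independent and its span contains all differences of elements of $V_0$, then $\overline\nu(\bV)=(-1)^{|J|}$. Otherwise, $\overline\nu(\bV)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\gamma\in J$, and pair the term of each $J'\subset J\setminus\{\gamma\}$ with the term of $J'\cup\{\gamma\}$. If $V_\gamma$ is a point, then adding it to a family replaces the Cayley cone by a pyramid. This does not change $\nu$, by \eqref{eqn:pyramid} and \eqref{eqn:mu-nu}, which proves (1).

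We prove (2) by induction on $|J|$. For $J=\emptyset$, we have $\overline\nu(\bV)=\nu(V_0)$. This is $1$ if $V_0$ is a point. Otherwise $c=c(V_0)\geq1$, and $\nu(V_0)=0$ because the $g$-polynomial has degree less than $(c+1)/2\leq c$.

Now let $\gamma\in J$. By (1), we may assume that $z_\gamma\neq0$. Adding $V_\gamma$ to a family $\bV'$ replaces $C(\bV')$ by its Lawrence extension along $(z_\gamma,0)$. The quotient $C(\bV')/(z_\gamma,0)$ is the Cayley cone of the image $\bV'/z_\gamma$ of $\bV'$ in $W/\RR z_\gamma$. So Lemma \ref{lemm:Lawrence} and \eqref{eqn:mu-nu} give
$$\nu(\bV',V_\gamma)=\nu(\bV')-\nu(\bV'/z_\gamma).$$
Therefore $\overline\nu(\bV)=-\overline\nu\big((V_\alpha)_{\alpha\in J_0\setminus\{\gamma\}}/z_\gamma\big)$, and the induction hypothesis applies.
\end{proof}

\section{Cones attached to set systems}\label{sec:set-systems}

\subsection{The construction}
Throughout this section, we fix the following data:
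\begin{itemize}
\item a non-empty finite set $\cT$ of \emph{labels}, and an integer $n_T\geq3$ for each $T\in\cT$;
\item a finite set $\cC$ of \emph{colors};
\item for each $\alpha\in\cC$, a family $\cS_\alpha$ of non-empty subsets of $\cT$ and a number $b_\alpha\in\{1,2\}$.
\end{itemize}
Consider the product of simplices
$$\Omega=\Big\{y=(y_{T,i})_{T\in\cT,\,i\in[n_T]}\ :\ y_{T,i}\geq0,\ \ \sum_{i}y_{T,i}=5\text{ for all }T\Big\}.$$
For a non-empty set $S\subset\cT$ and $\bi=(i_T)\in\prod_{T\in S}[n_T]$, we put
$$\ell_{S,\bi}(y)=\sum_{T\in S}(5-y_{T,i_T}).$$
Let $\cF_\alpha$ be the set of affine functions on $\Omega$ consisting of the constant $b_\alpha$ and all $\ell_{S,\bi}$ with $S\in\cS_\alpha$. Let $(u_\alpha)_{\alpha\in\cC}$ be the coordinates on $\RR^\cC$.

\begin{defi}\label{defi:cone}
The cone $\sigma$ attached to these data lies in the vector space of affine functions on $\Omega\times\RR^\cC$. It is generated by all $y_{T,i}$ and all $\ell-u_\alpha$ with $\alpha\in\cC$ and $\ell\in\cF_\alpha$.
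\end{defi}

All generators are positive at a point $(y,u)$ with $y$ in the relative interior $\Omega^\circ$ and $u_\alpha<0$, so $\sigma$ is strongly convex. The generators span all affine functions, and hence
\begin{equation}\label{eqn:dimension}
d_\sigma=1+|\cC|+\sum_{T\in\cT}(n_T-1).
\end{equation}

\subsection{Strata}
A function in $\cF_\alpha$ is \emph{active} for the color $\alpha$ at $y\in\Omega$ if its value at $y$ is minimal among the functions in $\cF_\alpha$. For $J\subset\cC$, we partition $\Omega^\circ$ according to which functions are active for the colors in $J$. We call the parts \emph{$J$-strata}, and denote the set of them by $\cE(J)$. Each stratum is defined by affine equations and strict inequalities, so it is a relatively open convex polyhedron.

The strata have a model which does not involve the numbers $n_T$. For $a\in\RR_{>0}^\cT$ and $S\subset\cT$, put $a(S)=\sum_{T\in S}a_T$, and consider the minimum of $b_\alpha$ and the numbers $a(S)$, $S\in\cS_\alpha$. We say that $S\in\cS_\alpha$ is \emph{active} for $\alpha$ at $a$ if $a(S)$ attains this minimum, and that the empty set is active for $\alpha$ if $b_\alpha$ attains it. The \emph{$J$-pattern} of $a$ is the list of the active sets for each $\alpha\in J$. Its \emph{support} $I\subset\cT$ is the union of these sets. A $J$-pattern and a tuple $\bi\in\prod_{T\in I}[n_T]$ determine a subset of $\cF_\alpha$ for each $\alpha\in J$: we replace each non-empty active set $S$ by $\ell_{S,\bi|_S}$, and the empty set by $b_\alpha$.

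We call a set $Y$ of pairs $(T,i)$ \emph{small} if for every $T$ there are at least two $i\in[n_T]$ with $(T,i)\notin Y$.

\begin{lemm}\label{lemm:patterns}
Let $J\subset\cC$ and let $Y$ be small. Consider the points $y\in\Omega$ whose set of vanishing coordinates is $Y$. The lists of active functions, for the colors in $J$, which occur at such points are exactly those determined by a $J$-pattern and a tuple $\bi\in\prod_{T\in I}[n_T]$ with $(T,i_T)\notin Y$ for all $T\in I$.
\end{lemm}

\begin{proof}
Given $y$, put $a_T=5-\max_iy_{T,i}$. This is positive because $Y$ is small. The minimum of $\ell_{S,\bi}(y)$ over all $\bi$ is $a(S)$. If $S$ is active at $a$ and $T\in S$, then $a_T\leq2$. So the largest of the coordinates $y_{T,i}$ is at least $3$, and it is attained at a unique index $i_T$. Hence the active functions at $y$ are determined by the pattern of $a$ and these indices.

Conversely, take $a\in\RR^\cT_{>0}$, let $I$ be the support of its $J$-pattern, and let $\bi$ be as in the statement. For $T\in I$, put $y_{T,i_T}=5-a_T\geq3$, and divide $a_T$ equally among the other coordinates $y_{T,i}$ with $(T,i)\notin Y$. For $T\notin I$, divide $5$ equally among the coordinates $y_{T,i}$ with $(T,i)\notin Y$. Then $5-\max_iy_{T,i}$ equals $a_T$ for $T\in I$, and exceeds $2$ for $T\notin I$. The sets $S\not\subset I$ therefore stay inactive, while the sets $S\subset I$ keep their values. So $y$ has the required active functions.
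\end{proof}

Taking $Y=\emptyset$, we see that a $J$-stratum $E$ is the same as a $J$-pattern together with a tuple $\bi$. We write $I(E)$ for the support of its pattern. In particular,
\begin{equation}\label{eqn:count}
\text{a pattern with support $I$ is the pattern of exactly $\textstyle\prod_{T\in I}n_T$ strata.}
\end{equation}
Let $\one_S\in\RR^\cT$ denote the indicator vector of $S$. For $E\in\cE(J)$, we define
$$V_\alpha(E)=\{\one_S: S\text{ is active for $\alpha$ on }E\},\qquad \bV(E)=(V_\alpha(E))_{\alpha\in J}.$$
We abbreviate $C(\bV(E))$, $\mu(\bV(E))$, $\nu(\bV(E))$ and $\overline\nu(\bV(E))$ to $C(E)$, $\mu(E)$, $\nu(E)$ and $\overline\nu(E)$. These depend only on the pattern of $E$. The differentials of the functions $y_{T,i_T}$, $T\in I(E)$, are linearly independent on $\Omega$, and hence $\codim E=c(\bV(E))$.

The next two lemmas are the tools for the two groups of contributions mentioned in the introduction.

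\begin{lemm}\label{lemm:support}
Let $E\in\cE(J)$ with $\mu(E)\neq0$. Then we can choose one active set $S_\alpha$ for each $\alpha\in J$ so that $I(E)=\bigcup_{\alpha\in J}S_\alpha$. Moreover, the active set of one color can be prescribed arbitrarily.
\end{lemm}

\begin{proof}
Choose the vectors $\one_{S_\alpha}$ as in Lemma \ref{lemm:Cayley}. For $T\in I(E)$, the $T$-th coordinate is non-negative and not identically zero on $C(E)$, so it cuts out a proper face. Thus $T$ belongs to some $S_\alpha$.
\end{proof}

\begin{lemm}\label{lemm:localization}
Let $0\in\cC$ be a color, let $J\subset\cC\setminus\{0\}$, and let $E_0\in\cE(\{0\})$. Then
$$\sum_{J'\subset J}(-1)^{|J\setminus J'|}\sum_{\substack{E'\in\cE(J'_0)\\E'\subset E_0}}\mu(E')=\sum_{\substack{E\in\cE(J_0)\\E\subset E_0}}(-1)^{\codim E}\,\overline\nu(E).$$
\end{lemm}

\begin{proof}
Each $E'\in\cE(J'_0)$ is a disjoint union of $J_0$-strata $E$. Additivity of the compactly supported Euler characteristic gives $(-1)^{\codim E'}=\sum_{E\subset E'}(-1)^{\codim E}$. Therefore
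$$\mu(E')=(-1)^{\codim E'}\nu(E')=\sum_{E\subset E'}(-1)^{\codim E}\,\nu\big((V_\alpha(E))_{\alpha\in J'_0}\big).$$
We conclude by summing over $E'$ and $J'$.
\end{proof}

\subsection{The $g$-polynomial in low degrees}

\begin{prop}\label{prop:g-formula}
Let $s\geq0$, and suppose that $n_T\geq2s+2$ for all $T$. Then
$$g_\sigma(t)\equiv(1-t)^{1+|\cC|-|\cT|}\sum_{J\subset\cC}\ \sum_{E\in\cE(J)}(1-t)^{|I(E)|}\,G^\circ_{C(E)}\pmod{t^{s+1}}.$$
\end{prop}

\begin{proof}
We evaluate \eqref{eqn:recursion} modulo $t^{s+1}$. For $\tau\preceq\sigma$, let $Y(\tau)$ be the set of pairs $(T,i)$ with $y_{T,i}\in\tau$. If $Y(\tau)$ is not small, then $\tau$ contains $n_T-1$ linearly independent vectors for some $T$. Then $d_\tau>2s$, so $G^\circ_\tau\equiv0$. We may therefore restrict to faces for which $Y=Y(\tau)$ is small.

Such a face is cut out by a linear form which is non-negative on $\sigma$ and positive on the constant function $5=\sum_iy_{T,i}$. After scaling, this form is the evaluation at a point $(y,u)$ with $y\in\Omega$ and $u_\alpha\leq\min_{\ell\in\cF_\alpha}\ell(y)$ for all $\alpha$. Conversely, every such point cuts out a face. Let $J$ be the set of colors for which equality holds. The generators lying in $\tau$ are the $y_{T,i}$ vanishing at $y$, and the $\ell-u_\alpha$ with $\alpha\in J$ and $\ell$ active for $\alpha$ at $y$. By Lemma \ref{lemm:patterns}, the faces under consideration correspond bijectively to triples $(J,E,Y)$, where $E\in\cE(J)$ and $Y$ is a small set avoiding the $|I(E)|$ pairs $(T,i_T)$ attached to $E$. We denote them by $\tau(J,E,Y)$.

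All elements of $\tau(J,E,\emptyset)$ vanish at a common point, so taking differentials is injective on the span of this face. The differential of $\ell_{S,\bi}-u_\alpha$ is $-\sum_{T\in S}dy_{T,i_T}-du_\alpha$, and that of $b_\alpha-u_\alpha$ is $-du_\alpha$. Hence $\tau(J,E,\emptyset)\simeq C(E)$. Removing one element from $Y$ gives a proper face of $\tau(J,E,Y)$ which contains all of its generators but one. So $\tau(J,E,Y)$ is obtained from $C(E)$ by taking $|Y|$ pyramids, and
$$G^\circ_{\tau(J,E,Y)}=\Big(\frac{t}{1-t}\Big)^{|Y|}G^\circ_{C(E)}.$$
In the sum of the right-hand side over $Y$, we may drop the condition that $Y$ is small, since a set which is not small has more than $s$ elements. The sum is then $(1-t)^{|I(E)|-\sum_Tn_T}\,G^\circ_{C(E)}$. Summing over $J$ and $E$, multiplying by $(1-t)^{d_\sigma}$ and using \eqref{eqn:dimension}, we get the formula.
\end{proof}

\section{The counterexamples}\label{sec:counterexample}

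\subsection{The set system}
Fix integers $k>r\geq2$. In this section, the implied constants in $O(\cdot)$ depend only on $k$ and $r$. The labels are a special label $*$ and the \emph{ordinary labels} $(R,+)$ and $(R,-)$, where $R$ runs over the $r$-element subsets of $[k]$. The number of ordinary labels is
$$w=2\binom{k}{r}.$$
For $j\in[k]$, we define the sets of labels
\begin{align*}
A_j^{\pm}&=\{(R,\pm):j\in R\},\\
B_j^{\pm}&=\{*\}\cup\{(R,\pm):j\notin R\}\cup\{(R,\mp):j\in R\}.
\end{align*}
Let $L$, $M$ and $N$ be integers with $L\geq2k+4$ and $M\geq N\geq2k+4$. We put $n_*=N$, and $n_T=L$ for every ordinary label $T$. The set of colors is $\cC=\{0\}\cup\cC'$ with $\cC'=[k]\times[M]$. We call $\{j\}\times[M]$ the $j$-th \emph{row}. Finally, we put
$$\cS_0=\{B_j^+,B_j^-:j\in[k]\},\quad b_0=1,\qquad\qquad \cS_\alpha=\{A_j^+,A_j^-\},\quad b_\alpha=2\quad\text{for $\alpha$ in row $j$}.$$
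Let $\sigma$ be the cone of Definition \ref{defi:cone}. By \eqref{eqn:dimension}, it is the cone over a rational polytope of dimension $kM+N+w(L-1)$. This dimension exceeds $2(k+1)$.

We will use two properties of these sets. The first is linear. Let $p^{\pm}\in\RR^\cT$ be the indicator vector of the set of all labels $(R,\pm)$, and put $x_j=\one_{A_j^+}-\one_{A_j^-}$. Then
\begin{equation}\label{eqn:relations}
\one_{B_j^{\pm}}=\one_{\{*\}}+p^{\pm}\mp x_j,\qquad p^+-p^-=\frac1r(x_1+\cdots+x_k).
\end{equation}
Thus all differences of the vectors $\one_{B_j^\pm}$ lie in the span of $x_1,\ldots,x_k$. The vectors $x_j$ are linearly independent. Indeed, a relation $\sum c_jx_j=0$ gives $\sum_{j\in R}c_j=0$ for all $R$, and since $r<k$, this forces all $c_j$ to be equal, and hence zero.

The second property is that a few of the sets cannot cover all labels. Any $q$ of the sets $A_l^\pm$ leave at least $\beta(q)$ ordinary labels uncovered, where
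$$\beta(q)=\min\left\{\binom{k-i}{r}+\binom{k-i'}{r}\ :\ 0\leq i,i'\leq k,\ \ i+i'\leq q\right\}.$$
Here $i$ and $i'$ count the chosen sets of each sign. The labels outside $B_j^+$ are the $(R,+)$ with $j\in R$ and the $(R,-)$ with $j\notin R$, and similarly for $B_j^-$. Hence one of the sets $B_j^\pm$, together with any $q$ of the sets $A_l^\pm$ with $l\neq j$, leaves at least $\delta(q)$ ordinary labels uncovered, where
$$\delta(q)=\min\left\{\binom{k-1-i}{r-1}+\binom{k-1-i'}{r}\ :\ 0\leq i,i'\leq k-1,\ \ i+i'\leq q\right\}.$$

\subsection{The leading terms}
For $J\subset\cC'$, we define
$$\Gamma(J)=\sum_{J'\subset J}(-1)^{|J\setminus J'|}\sum_{E\in\cE(J')}\mu(E),\qquad \Gamma_0(J)=\sum_{J'\subset J}(-1)^{|J\setminus J'|}\sum_{\substack{E\in\cE(J'_0)\\ {*}\in I(E)}}\mu(E).$$
The condition $*\in I(E)$ says that some $B_j^\pm$ is active on $E$. Alternating sums of this kind are familiar from the study of face numbers of Minkowski sums \cite{Wei12,AS16}.

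\begin{prop}\label{prop:leading}
For $1\leq s\leq k+1$, we have $g_s(\sigma)=O(M^sL^w)$. More precisely,
$$g_s(\sigma)=\sum_{\substack{J\subset\cC'\\|J|=s}}\Gamma(J)+\sum_{\substack{J\subset\cC'\\|J|=s-1}}\Gamma_0(J)+O(M^{s-1}L^w).$$
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:g-formula}, in which $1+|\cC|-|\cT|=kM+1-w$, and we expand
$$(1-t)^{kM}=\sum_{K\subset\cC'}(-t)^{|K|}.$$
This writes $g_s(\sigma)$ as a sum over triples $(K,J',E)$, where $K,J'\subset\cC'$ and $E$ is either a $J'$-stratum or a $J'_0$-stratum. The summand is the coefficient of $t^s$ in
$$(-t)^{|K|}(1-t)^{1-w+|I(E)|}\,G^\circ_{C(E)}.$$
By \eqref{eqn:mu-nu}, it vanishes unless $|K|+|J'|\leq s$ in the first case, and $|K|+|J'|\leq s-1$ in the second. When equality holds, it equals $(-1)^{|K|}\mu(E)$. Since $|J'|\leq k+1$, only boundedly many patterns occur up to renaming colors within rows, so all summands are $O(1)$.

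There are $O(M^q)$ pairs $(K,J')$ with $|K\cup J'|=q\leq s$. By \eqref{eqn:count}, each pair occurs with $O(L^w)$ strata satisfying $*\notin I(E)$, and with $O(NL^w)$ strata satisfying $*\in I(E)$. The latter are all $J'_0$-strata. Since $N\leq M$, the whole sum is $O(M^sL^w)$. Up to an error of $O(M^{s-1}L^w)$, we only need to keep the $J'$-strata with $|K\cup J'|=s$, and the $J'_0$-strata with $*\in I(E)$ and $|K\cup J'|=s-1$. In both cases $K$ and $J'$ are disjoint and the summand is $(-1)^{|K|}\mu(E)$. Grouping the terms by $J=K\cup J'$ gives the formula.
\end{proof}

\subsection{The main estimates}
We first locate the strata which can contribute to the right-hand side of Lemma \ref{lemm:localization}. This is where we use that $b_0$ is smaller than the other $b_\alpha$.

\begin{lemm}\label{lemm:ties}
Let $J\subset\cC'$ and $E\in\cE(J_0)$, and let $a\in\RR_{>0}^\cT$ be a point with the same $J_0$-pattern as $E$. Suppose that $\overline\nu(E)\neq0$, and that $B_j^+$ or $B_j^-$ is active on $E$ for some row $j$ meeting $J$. Then:
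\begin{enumerate}
\item if $\alpha\in J$ lies in row $l$, then its active sets are exactly $A_l^+$ and $A_l^-$, and $\langle x_l,a\rangle=0$;
\item $J$ has at most one element in each row;
\item the empty set is not active for the color $0$.
\end{enumerate}
\end{lemm}

\begin{proof}
By symmetry, we may assume that $B_j^+$ is active, so that $a(B_j^+)\leq1$. By Proposition \ref{prop:nubar}(1), every color in $J$ has at least two active sets.

Since $A_j^-\subset B_j^+$, we have $a(A_j^-)\leq1<2$. So the empty set is not active for the colors in row $j$. As $J$ meets this row, both $A_j^+$ and $A_j^-$ are active, and $\langle x_j,a\rangle=0$. Now \eqref{eqn:relations} gives $\langle p^+,a\rangle\leq a(B_j^+)\leq1$. Hence $a(A_l^+)\leq1$ for every $l$, and the empty set is not active in any row. This proves (1).

By (1), we can apply Proposition \ref{prop:nubar}(2), with $z_\alpha=x_l$ for $\alpha$ in row $l$. The family $(z_\alpha)_{\alpha\in J}$ must be linearly independent, which gives (2). Its span must contain all differences of elements of $V_0(E)$. But it does not contain $\one_{B_j^+}-\one_\emptyset$, whose coordinate at $*$ is non-zero. This gives (3).
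\end{proof}

\begin{prop}\label{prop:estimates}
Let $J\subset\cC'$.
\begin{enumerate}
\item If $|J|\leq k+1$, then $\Gamma(J)=O(L^{w-\beta(|J|)})$.
\item If $|J|\in\{k-1,k\}$ and $J$ misses some row, then $\Gamma_0(J)=O(NL^{w-\delta(|J|)})$.
\item If $J$ has exactly one element in each row, then $\Gamma_0(J)=NL^w$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.} We prove (1). Let $J'\subset J$ and $E\in\cE(J')$ with $\mu(E)\neq0$. By Lemma \ref{lemm:support}, $I(E)$ is a union of at most $|J|$ of the sets $A_l^\pm$, so it has at most $w-\beta(|J|)$ elements. There are $O(1)$ patterns and $\mu(E)=O(1)$, so the assertion follows from \eqref{eqn:count}.

\smallskip
\noindent\textbf{Step 2.} We prove (2). The number $\Gamma_0(J)$ is the sum of the expressions in Lemma \ref{lemm:localization} over those $E_0\in\cE(\{0\})$ on which some $B_j^\pm$ is active. We split these $E_0$ into two groups.

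The first group consists of those $E_0$ on which $B_j^+$ or $B_j^-$ is active for some row $j$ missed by $J$. Here we use the left-hand side of Lemma \ref{lemm:localization}. Let $E'\subset E_0$ be a $J'_0$-stratum with $\mu(E')\neq0$. We apply Lemma \ref{lemm:support}, prescribing this set $B_j^\pm$ for the color $0$. It shows that $I(E')$ is the union of $B_j^\pm$ and at most $|J|$ sets $A_l^\pm$ with $l\neq j$. So $I(E')$ contains at most $w-\delta(|J|)$ ordinary labels. By \eqref{eqn:count}, the total contribution of the first group is $O(NL^{w-\delta(|J|)})$.

For the remaining $E_0$, we claim that every term on the right-hand side of Lemma \ref{lemm:localization} vanishes. Suppose that $E\subset E_0$ has $\overline\nu(E)\neq0$, and choose a point $a$ with the same pattern. Lemma \ref{lemm:ties} applies to $E$. Since $|J|\geq k-1$, part (2) of that lemma shows that $J$ misses exactly one row $j$, and part (1) gives $\langle x_l,a\rangle=0$ for all $l\neq j$. Put $\theta=\langle x_j,a\rangle$ and $\kappa=a_*+\langle p^+,a\rangle$. By \eqref{eqn:relations}, for $l\neq j$ we have
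$$a(B_j^+)=\kappa-\theta,\qquad a(B_l^-)=\kappa-\frac{\theta}{r},\qquad a(B_l^+)=\kappa,\qquad a(B_j^-)=\kappa+\Big(1-\frac1r\Big)\theta.$$
The smallest of these numbers is $a(B_j^+)$ if $\theta\geq0$, and $a(B_j^-)$ if $\theta\leq0$. As some set in $\cS_0$ is active, one of $B_j^\pm$ is active. Then $E_0$ belongs to the first group, which is a contradiction. This proves (2).

\smallskip
\noindent\textbf{Step 3.} We prove (3). By Lemma \ref{lemm:localization},
$$\Gamma_0(J)=\sum_{E\in\cE(J_0),\ {*}\in I(E)}(-1)^{\codim E}\,\overline\nu(E).$$
Since $J$ meets every row, Lemma \ref{lemm:ties} applies to each non-zero term and gives $\langle x_l,a\rangle=0$ for all $l$. By \eqref{eqn:relations}, the $2k$ numbers $a(B_j^\pm)$ are then equal. So only one pattern can contribute: the one in which all $A_l^\pm$ and all $B_j^\pm$ are active, and the empty set is never active. This pattern does occur, at any point $a$ whose coordinates are all equal and sufficiently small. Its support is $\cT$, so it is the pattern of $NL^w$ strata. By \eqref{eqn:relations} and the independence of the $x_l$, these strata have codimension $k$, and Proposition \ref{prop:nubar}(2) gives $\overline\nu(E)=(-1)^k$. Hence each of them contributes $1$.
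\end{proof}

\subsection{Proof of Theorems \ref{theo:main} and \ref{theo:exponent}}
We now take $M$ and $N$ to be powers of $L$.

\begin{prop}\label{prop:asymptotics}
Put $\delta=\delta(k-1)$. Suppose that $\delta(k)\geq1$, and let $m$ be an integer with
$$\delta\leq m\leq\beta(k)\qquad\text{and}\qquad m<\delta+\beta(k+1).$$
Let $M=L^m$ and $N=L^\delta$. Then, as $L\to\infty$,
$$h_k(\sigma)=O\big(L^{(k-1)m+w}\big)\qquad\text{and}\qquad g_{k+1}(\sigma)=\big(1+O(L^{-1})\big)L^{km+w+\delta}.$$
\end{prop}

\begin{proof}
We have $\delta\geq\delta(k)\geq1$, so $M\geq N\geq L$. A set of $k-1$ colors in $\cC'$ misses some row. Thus Propositions \ref{prop:leading} and \ref{prop:estimates} give
$$g_k(\sigma)=O\big(M^kL^{w-\beta(k)}\big)+O\big(M^{k-1}NL^{w-\delta}\big)+O\big(M^{k-1}L^w\big)=O\big(M^{k-1}L^w\big).$$
The same bound holds for $g_s(\sigma)$ with $s<k$, by Proposition \ref{prop:leading}, and hence for $h_k(\sigma)$.

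Exactly $M^k$ subsets of $\cC'$ have one element in each row, and every other subset of size $k$ misses a row. Therefore
$$g_{k+1}(\sigma)=M^kNL^w+O\big(M^kNL^{w-\delta(k)}\big)+O\big(M^{k+1}L^{w-\beta(k+1)}\big)+O\big(M^kL^w\big).$$
By our assumptions, each error term is $O(M^kNL^{w-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Take $r=2$, so that $w=k(k-1)$. We have
$$\delta(k-1)=\min_{0\leq i\leq k-1}\left(k-1-i+\binom i2\right)=k-2,\qquad \delta(k)=\min_{1\leq i\leq k-1}\left(k-1-i+\binom{i-1}2\right)=k-3.$$
By convexity, the minimum defining $\beta$ is attained when $i$ and $i'$ are as equal as possible. This gives
$$\beta(k)=\left\lfloor\frac{(k-1)^2}{4}\right\rfloor,\qquad\beta(k+1)=\left\lfloor\frac{(k-2)^2}{4}\right\rfloor.$$
For $k\geq7$, we have $\beta(k)\geq k+1$ and $\beta(k+1)\geq6$. So $m=k+1$ satisfies the hypotheses of Proposition \ref{prop:asymptotics}. Let $P_L$ be a rational cross-section of the resulting cone. The two exponents in the proposition are
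$$(k-1)m+w=2k^2-k-1,\qquad km+w+\delta=2k^2+k-2.$$
The inequalities $g_k\leq h_k$ and $g_{k+1}\leq h_{k+1}$ hold because all $g_j$ are non-negative. Finally,
$$k(2k^2+k-2)=(k+1)(2k^2-k-1)+1,$$
so $g_{k+1}(P_L)^k/h_k(P_L)^{k+1}$ tends to infinity with $L$. By Lemma \ref{lemm:LW}, neither vector is an $M$-sequence for $L\gg0$.
\end{proof}

\begin{exam}
For $k=7$, the ordinary labels are two copies of the $21$ edges of the complete graph on seven vertices. The polytope $P_L$ has dimension $7L^8+L^5+42(L-1)$, and
$$g_7(P_L)=O(L^{90}),\qquad g_8(P_L)\sim L^{103}.$$
Macaulay's inequality would force $g_8(P_L)=O(L^{720/7})$, whereas $103=721/7$.
\end{exam}

\begin{proof}[Proof of Corollary \ref{coro:no-ring}]
Take $P=P_L$ with $L\gg0$, and consider the two toric varieties in \eqref{eqn:IH}. Both graded vector spaces are concentrated in even degrees. After halving the degrees, an algebra structure as in the statement would exhibit the $h$-vector or the $g$-vector of $P$ as an $M$-sequence.
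\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:exponent}]
Fix $r\geq2$ with $2r/(r+2)>2-\varepsilon$, and let $k\to\infty$. We claim that both $\delta(k-1)$ and $\delta(k)$ equal $(1+o(1))\binom{k}{r-1}$. Taking $i=0$ and $i'=k-1$ gives
$$\delta(k)\leq\delta(k-1)\leq\binom{k-1}{r-1}.$$
For the lower bound, let $i+i'\leq k$. If $i\leq k^{1-1/(2r)}$, then $\binom{k-1-i}{r-1}=(1+o(1))\binom{k}{r-1}$. Otherwise, $\binom{k-1-i'}{r}\geq\binom{i-1}{r}$ is at least a positive multiple of $k^{r-1/2}$, which exceeds $\binom{k}{r-1}$ for large $k$. This proves the claim.

We also have $\beta(k)\geq\beta(k+1)\geq\binom{\lfloor k/2\rfloor}{r}$. So for large $k$, Proposition \ref{prop:asymptotics} applies with $m=\delta$. The ratio of the two exponents in the proposition is
$$\frac{(k+1)\delta+w}{(k-1)\delta+w}=1+\frac{2}{k-1+w/\delta}.$$
Since $w/\delta=(2/r+o(1))k$, this ratio exceeds $1+(2-\varepsilon)/k$ for all sufficiently large $k$. For each such $k$, a rational cross-section of $\sigma$ has the required property once $L$ is large.
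\end{proof}

\end{document}
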